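\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{cyr}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{cyr}{"58}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LG}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\bd}{\mathbf d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rbar}{\overline{R}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Frob}{\operatorname{Frob}}
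\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ur}{\mathrm{ur}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Ranks of hyperelliptic Jacobians]{Minimisation of 2-coverings and the ranks of hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost all Jacobians of hyperelliptic curves over $\Q$ are expected to have rank $0$ or $1$. We prove this in every genus $g\ge2$, when the curves $y^2=f(x)$ are ordered by the Weil height of $f\in\Q[x]$. Half of the Jacobians have $2^\infty$-Selmer corank $0$, half have corank $1$, and the $2$-Selmer groups follow the distribution of Poonen and Rains. When $f$ is required to have integer coefficients, we show that the average rank is bounded and that a positive proportion of the Jacobians have trivial Mordell--Weil group.
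\end{abstract}

\maketitle

\section{Introduction}

\subsection{Families of hyperelliptic curves}

Fix an integer $g\ge2$, and put $m=g+1$ and $n=2m$. A binary form $f=\sum_{i=0}^n f_ix^iz^{n-i}$ with discriminant $\Delta=\Delta(f)\ne0$, over a field $K$ of characteristic not $2$, defines a curve $C_f:y^2=f(x,z)$ of genus $g$. We write $J_f$ for its Jacobian. No point of $C_f$ is marked, so for $g=2$ we obtain all curves of genus $2$.

The Galois module $M=J_f[2]$ consists of the even subsets of the roots of $f$, modulo complements. The odd subsets, modulo complements, form a torsor under $M$. Its class $w\in H^1(K,M)$ maps to the class of $\Pic^1$ in $H^1(K,J_f)$. Neither $M$ nor $w$ changes when $f$ is multiplied by a scalar.

\begin{definition}
The {\em height} of a form with integer coefficients is $H(f)=\max|f_i|$. The {\em Weil height} of a form with rational coefficients is the height of the point $(1:f_0:\ldots:f_n)\in\PP^{n+1}(\Q)$.
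\end{definition}

For $J=J_f$ over $\Q$, let $r_\infty(J)$ be the corank of the $2^\infty$-Selmer group. This is an upper bound for the rank of $J(\Q)$, with equality if $\Sha(J)[2^\infty]$ is finite. We determine the distributions of $r_\infty(J)$ and of $\dim\Sel_2(J)$ when the forms are ordered by Weil height. The answer involves the probability distribution
\[ \alpha_r=\prod_{j\ge0}(1+2^{-j})^{-1}\prod_{j=1}^r\frac{2}{2^j-1}\qquad(r\ge0). \]

\begin{example}
Order the curves of genus $2$ by Weil height. By Theorem~\ref{thm:weil}, the $2$-Selmer group has dimension $1,2,3,4,\ldots$ with densities $0.2097$, $0.4194$, $0.2796$, $0.0799,\ldots$. A $2$-descent therefore almost never proves that the rank is $0$. Nevertheless the rank is $0$ for at least half of the curves, and is at most $1$ for almost all of them.
\end{example}

\subsection{Relation to previous work}

Fisher and Liu \cite{FL} represent a $2$-covering of a genus $2$ Jacobian by a pair of quadratic forms, the first of which is fixed, and show how to minimise such a model. Their purpose is to bound ranks, by computing the Cassels--Tate pairing as in \cite{FY}. We minimise the same models, in any genus, in order to count them. The key point is to regard a model as a rational point on a Lagrangian Grassmannian.

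The average size of the $2$-Selmer group was bounded by Bhargava and Gross \cite{BG} for hyperelliptic curves with a marked Weierstrass point, and by Shankar and Wang \cite{SW} for those with a marked non-Weierstrass point. See \cite{BSW2} for other global fields. Without a marked point, Bhargava, Shankar and Swaminathan \cite{BSS}, building on \cite{Sw}, construct integral representatives that satisfy congruences modulo the leading coefficient, and count them when $g=1$. Our integrality condition plays the part of those congruences. Bhargava, Gross and Wang \cite{BGW} count the $2$-coverings of $\Pic^1$ in every genus, and the Dokchitsers show in an appendix that both parities of Selmer rank occur with positive proportion. These results do not bound the rank of $J$ when $\Pic^1$ has no locally soluble $2$-covering.

Poonen and Rains \cite[Conjecture 1.8]{PR} predicted the distribution of $\dim\Sel_2(J)$ for even $g$, and made no prediction for odd $g$. Distributions of this kind are known for the quadratic twists of a fixed variety. Swinnerton-Dyer \cite{SD} and Klagsbrun, Mazur and Rubin \cite{KMR} introduced the Markov chain that we use, and Keliher and Park \cite{KP} apply it to a fixed hyperelliptic curve under the extended Riemann hypothesis. Smith \cite{Sm} determined the distribution of $2^\infty$-Selmer groups for the twists of a fixed abelian variety, subject to hypotheses on its torsion.

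From Smith we take the idea of comparing twists on a grid of primes, where the top order terms outnumber all the others. In our families the module $M$ varies. We deal with this using the count of models and the averaged Chebotarev theorem of Lemke Oliver and Smith \cite{LS}. We present Selmer groups by matrices over a group ring, in the manner of Mazur and Rubin \cite{MR} and Nekov\'a\v{r} \cite{N}.

\section{Statement of the results}

\begin{theorem}\label{thm:weil}
Let $g\ge2$, and order the forms $f$ of degree $2g+2$ with rational coefficients by Weil height.
\begin{enumerate}
\item The forms with $r_\infty(J_f)=0$ have density $1/2$, and so do those with $r_\infty(J_f)=1$.
\item For each $r\ge0$, the forms with
\[ \dim\Sel_2(J_f)=\begin{cases} r+1&\text{if $g$ is even,}\\ r&\text{if $g$ is odd}\end{cases} \]
have density $\alpha_r$.
\end{enumerate}
\end{theorem}

For even $g$, part (ii) is the distribution predicted in \cite[Conjecture 1.8(a)]{PR}, where we measure the coefficients jointly by their Weil height.

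\begin{theorem}\label{thm:int}
Let $g\ge2$, and order the forms $f$ of degree $2g+2$ with integer coefficients by height. Then the average of $\dim\Sel_2(J_f)$, and hence the average rank of $J_f(\Q)$, is bounded. Moreover each of the following holds for a set of forms of positive lower density.
\begin{enumerate}
\item $C_f$ is everywhere locally soluble and $\dim\Sel_2(J_f)=r$, where $r\ge1$ is any given integer.
\item $J_f(\Q)=0$, and $\Sha(J_f)[2^\infty]$ has order $2$ if $g$ is even and order $1$ if $g$ is odd.
\item $C_f$ is everywhere locally soluble, $J_f(\Q)=0$ and $\Sha(J_f)[2^\infty]\cong(\Z/2\Z)^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Both theorems are unconditional. We do not prove that the Jacobians with $r_\infty=1$ have rank $1$; this would follow from the finiteness of $\Sha$. Nor do we obtain exact densities for forms with integer coefficients, since the proof of Theorem~\ref{thm:weil} uses the common denominator as a twisting parameter.
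\end{remark}

Besides standard facts about descent and algebraic groups, and the count of points on flag varieties recalled in Section~\ref{sec:count}, we use the following results.
\begin{itemize}
\item[(A)] The proportion of integral forms of height at most $X$ with $p^2\mid\Delta$ for some prime $p>B$ tends to $0$ as $B,X\to\infty$. This is elementary for $p\le X^{1/2}$, and follows from \cite[Theorem 5]{BSW1} for larger $p$.
\item[(B)] Let $k\ge2$ and $0<\eta<1$. There is a constant $c>0$ such that, with $O(D^{2\eta})$ exceptions, every Galois extension $E\neq\Q$ of $\Q$ of degree at most $k$ and absolute discriminant at most $D$ satisfies
\[ \Big|\sum_{p\le Z}\chi(\Frob_p)\Big|\le\frac{Z}{\log Z}\exp(-c\sqrt{\log Z}) \]
for all faithful irreducible characters $\chi$ of $\Gal(E/\Q)$ and all $Z\ge(\log D)^{2+k/(2\eta)}$. See \cite[Section 1.2]{LS}.
\item[(C)] A place $v$ is {\em deficient} if $C_f$ has no $\Q_v$-rational divisor of degree $g-1$. Let $\nu$ be the number of such places, modulo $2$. The class $c$ of $\Pic^{g-1}$ lies in $\Sha(J_f)$, and the Cassels--Tate pairing satisfies $\langle a,a\rangle=\langle a,c\rangle$ and $\langle c,c\rangle=\nu/2$. If $J_f(\Q)[2]=0$ then $r_\infty(J_f)\equiv\dim\Sel_2(J_f)+\nu\pmod 2$. See \cite{PSt}.
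\item[(D)] In any family of everywhere locally soluble curves $C_f$ defined by finitely many congruence conditions, and ordered by height, the average number of elements of $\Sel_4(J_f)$ that map to $w\in\Sel_2(J_f)$ is at most $2$. See \cite[Theorem 6]{BGW} and its extension there to congruence families.
\end{itemize}

In Sections~\ref{sec:models} and~\ref{sec:count} we minimise and count models, and bound the average rank. The rest of Theorem~\ref{thm:int} is proved in Section~\ref{sec:twist}. Sections~\ref{sec:two} and~\ref{sec:proof} prove Theorem~\ref{thm:weil}. Implied constants may always depend on $g$.

\section{Models and minimisation}\label{sec:models}

Let $V=U\oplus U^*$ be the split quadratic lattice of rank $n$, where $U$ and $U^*$ are isotropic with dual bases $e_1,\ldots,e_m$ and $e_1^*,\ldots,e_m^*$. Let $G=\operatorname{SO}(V)/\mu_2$, and let $\iota\in\operatorname{O}(V)$ be the reflection that swaps $e_m$ and $e_m^*$. We give $V\oplus V$ the alternating form
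\[ ((a,b),(a',b'))\mapsto\langle a,b'\rangle-\langle b,a'\rangle, \]
and write $\LG$ for its variety of Lagrangian subspaces. The group $G$ acts on $\LG$ and on $\wedge^n(V\oplus V)$.

\begin{definition}
A {\em model} for $f$ over $K$ is a generator $\xi$ of $\wedge^n\Lambda$, where $\Lambda\in\LG(K)$, that is sent to $f(x,z)\,e_1\wedge\ldots\wedge e_m^*$ by the map $(a,b)\mapsto xa-zb$. We call $\Lambda$ {\em regular} if $\Delta(f)\ne0$. A model is {\em integral} if its coordinates in $\wedge^n(V\oplus V)$ are integral.
\end{definition}

If $f_n\ne0$ then $\Lambda$ is the graph of a self-adjoint operator $T$ with $f=f_n\det(x-zT)$, and the coordinates of $\xi$ are $\pm f_n$ times the minors of $T$. For $g=2$, a model $(\lambda,H)$ in the sense of \cite{FL} corresponds to $T=(\lambda\mathbf G)^{-1}\mathbf H$. Changes of the variables $x,z$ come from the action of $\GL_2$ on $V\oplus V$, which commutes with that of $\operatorname{O}(V)$.

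Every form has a model. Write $f=\sum_{j,k=0}^m c_{jk}x^{j+k}z^{n-j-k}$, with $c_{jk}=c_{kj}$ depending linearly on $f$ over $\Z[1/2]$. Put $u_0=(0,-e_1)$, $u_k=(e_k,0)$ for $k\ge1$, and $e_0^*=e_{m+1}^*=0$. The vectors
\[ (e_i,e_{i+1})\quad(1\le i<m),\qquad (e_{j+1}^*,e_j^*)+\sum_k c_{jk}u_k\quad(0\le j\le m) \]
span a Lagrangian $\Lambda_f$, which meets $U\oplus U$ in dimension $m-1$. A Laplace expansion along the rows belonging to $U^*$ shows that their exterior product, with a suitable sign, is a model $\kappa(f)$ for $f$. Its coordinates are polynomials in $f$ over $\Z[1/2]$.

Suppose that $\Delta(f)\ne0$. Over a separable closure of $K$, after a change of variables, $T$ has an orthonormal basis of eigenvectors. So $G$ acts transitively on the models for $f$. The stabiliser consists of the even sign changes of this basis, modulo $-1$, and is therefore $M$. The {\em class} of $\xi$ is the class in $H^1(K,M)$ of the torsor $\{\gamma\in G:\gamma\kappa(f)=\xi\}$. As usual, this identifies the $G(K)$-orbits of models for $f$ with the kernel of $H^1(K,M)\to H^1(K,G)$. Applying $\iota$ adds $w$ to the class. The similitude that scales $U$ by $c$ and fixes $U^*$ defines an element of $G(K)$ taking $\Lambda_f$ to $\Lambda_{cf}$. Hence the class depends only on $\Lambda$.

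The next lemma is a version of the description of distinguished orbits in \cite{SW}.

\begin{lemma}\label{lem:iso}
Let $\Lambda\in\LG(K)$ be regular, and let $W\subset V_K$ be isotropic of dimension $r\ge1$. Then $\dim\Lambda\cap(W\oplus W)\le r-1$. If equality holds and $r=m$, then $\Lambda$ has class $0$ or $w$.
\end{lemma}

\begin{proof}
We first work over a separable closure, where we may suppose that $\Lambda$ is the graph of $T$. The intersection is isomorphic to $W\cap T^{-1}W$. No eigenvector of $T$ is isotropic, so $W$ contains no non-zero $T$-stable subspace. This proves the inequality.

Suppose that equality holds with $r=m$. The spaces $W\cap T^{-1}W\cap\ldots\cap T^{-k}W$ then drop in dimension by one at each step. So $W=\langle v,Tv,\ldots,T^{m-1}v\rangle$ for a vector $v$ that is unique up to scaling, and $\langle v,T^iv\rangle=0$ for $i\le n-2$. In an orthonormal eigenbasis, with eigenvalues $\theta_j$, these equations say that $v_j^2=c/f'(\theta_j)$ for some $c\ne0$. Hence the sign changes, modulo $-1$, act simply transitively on the possible $W$. There is therefore a unique element of $\operatorname{O}(V)/\mu_2$ taking $(\Lambda_f,U)$ to $(\Lambda,W)$. It is defined over $K$, and so belongs to $G(K)$ or $\iota G(K)$.
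\end{proof}

\begin{theorem}[Minimisation]\label{thm:min}
Let $K=\Q_v$, and let $\eps\in H^1(K,M)$ be the Kummer image of the class of a $K$-rational divisor $D$ of degree $0$ on $C_f$. Then $\eps$ is the class of a model for $f$. If $v=p>n$ and $f\in\Z_p[x,z]$ is primitive, then this model may be taken to be integral.
\end{theorem}

If $C_f(K)\ne\emptyset$ then every point of $J_f(K)$ is represented by such a divisor.

\begin{proof}
Let $R=K$ for the first statement and $R=\Z_p$ for the second. Thanks to $\iota$, we need only realise one of $\eps$ and $\eps+w$. By Lemma~\ref{lem:iso}, a change of variables alters classes at worst by adding $w$. So we may assume that $f_n\in R^\times$. We may also assume that $D$ avoids the Weierstrass points and the points at infinity.

Let $\pi:C_f\to\PP^1$ be the double cover. The bundle $\pi_*\cO(D)$ has rank $2$ and degree $-m$, and multiplication by $y$ is a twisted endomorphism of it with trace $0$. We extend it to a bundle $\cE$ on $\PP^1_R$ with $y:\cE\to\cE(m)$. To do this when $R=\Z_p$, choose a $y$-stable lattice at the generic point of the special fibre. The resulting reflexive sheaf is locally free, since $\PP^1_R$ is regular of dimension $2$. Now $\det\cE\cong\cO(-m)$, so $b(s,s')=s\wedge ys'$ is a symmetric pairing $\cE\times\cE\to\cO$.

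Let $E$ be the $R[x]$-module of sections of $\cE$ over the affine line, and put $N=E/yE$. This is a module over $R[\theta]=R[x]/(f)$. It is free over $R$, because $y^2=f$ and so $y$ is injective on $E\otimes k$, where $k$ is the residue field of $R$. The pairing $b$ induces a pairing $N\times N\to R[\theta]$. Let $\langle s,s'\rangle$ be the coefficient of $\theta^{n-1}$ in $b(s,s')$.

This form is unimodular. Indeed if $s\in E\otimes k$ maps to its kernel, then $s'\wedge ys\equiv0\pmod f$ for all $s'$. So $ys$ is divisible by $f=y^2$, and $s$ is divisible by $y$. The form is also split. Indeed $H^0(\cE_K(-1))=0$, so $H^0(\cE_K(m-1))$ has dimension $m$ and injects into $N_K$, and on this subspace $b$ takes values of degree at most $n-2$. The rational section $1$ of $\cO(D)$ freely generates $N_K$ over $K[\theta]$. Thus $N\cong V_R$, and multiplication by $\theta$ gives a model for $f$ with coordinates in $R$.

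It remains to find its class. The function $b(1,1)$ has divisor $\pi_*D$. So if $D=\sum n_PP$, then the form on $N_K=K[\theta]$ is the twist of the form for $D=0$ by an element
\[ \delta\in K^\times\prod(x(P)-\theta)^{n_P}. \]
For $D=0$ the class is $0$ or $w$, by Lemma~\ref{lem:iso} applied to $\langle1,\theta,\ldots,\theta^{m-1}\rangle$. Our class therefore has the same image as $\delta$ in $H^1(K,(\operatorname{Res}_{K[\theta]/K}\mu_2)/\mu_2)$. So does $\eps$, by \cite[Section 9]{PSc}. The kernel of the map from $H^1(K,M)$ to this group is $\{0,w\}$.
\end{proof}

At the remaining places a weaker statement is enough.

\begin{lemma}\label{lem:compact}
Let $\mathcal K$ be a compact set of forms over $\Q_v$ with non-zero discriminant. There is a bounded set that meets every $G(\Q_v)$-orbit of models for forms in $\mathcal K$.
\end{lemma}

\begin{proof}
We may work near a single form $f^0$, with non-zero leading coefficient. For $f$ near $f^0$ the algebra $\Q_v[\theta]=\Q_v[x]/(f^0)$ is generated by a root $h_f(\theta)$ of $f$, where the polynomial $h_f$ depends continuously on $f$. Every self-adjoint operator belonging to $f$ is then $h_f(T)$ for a self-adjoint operator $T$ belonging to $f^0$. Such $T$ lie in finitely many orbits.
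\end{proof}

\begin{remark}\label{rem:global}
Let $f$ be defined over $\Q$. Suppose that $\eps\in H^1(\Q,M)$ is, at each place $v$, the class of a model $\xi_v$ for $f$, and that almost all $\xi_p$ are integral. The split adjoint group $G$ satisfies the Hasse principle for $H^1$ and has class number one \cite[Chapters 6 and 8]{PlR}. So $\eps$ is the class of a model $\xi$ over $\Q$ that is $G(\R)$-equivalent to $\xi_\infty$ and satisfies $\|\xi\|_p\le\max(1,\|\xi_p\|_p)$ for all $p$. Here $\|\cdot\|_p$ is the maximum norm.
\end{remark}

\section{Weights and the counting of models}\label{sec:count}

Let $\Lambda\in\LG(\Q)$, and let $\xi$ generate $\wedge^n\Lambda$. For an adelic point $\gamma$ of $G$ or of $\Sp(V\oplus V)$ we put $\Ht(\gamma\Lambda)=\prod_v\|\gamma_v\xi\|_v$, using the Euclidean norm at infinity. The anticanonical bundle of $\LG$ is $\cO(n+1)$. By the theorems of Franke, Manin and Tschinkel \cite{FMT} and Peyre \cite[Section 6]{Pe}, for fixed $\gamma\in G(\R)$ we have
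\begin{equation}\label{eq:fmt}
\#\{\Lambda\in\LG(\Q):\Ht(\gamma\Lambda)\le X\}\sim c_nX^{n+1},
\end{equation}
and these points are equidistributed in $\LG(\Z/Q\Z)$ for each $Q$. The constant $c_n$ is independent of $\gamma$, since the archimedean volume in Peyre's formula is invariant under automorphisms.

We call $\Lambda$ {\em generic} if it is regular and its class is neither $0$ nor $w$. Let $A^+$ be the set of $a\in G(\R)$ given by $e_i\mapsto t_i^{-1}e_i$ and $e_i^*\mapsto t_ie_i^*$ with $t_1\ge\ldots\ge t_m\ge1$. We put $\delta(a)=\prod t_i^{-2(m-i)}$.

\begin{lemma}\label{lem:weights}
There is a function $\Phi$ on $A^+$, integrable for the measure $\delta(a)\prod dt_i/t_i$, such that for all $X>0$ the number of generic $\Lambda$ with $\Ht(a\Lambda)\le X$ is at most $\Phi(a)X^{n+1}$.
\end{lemma}

\begin{proof}
Order the basis of $V\oplus V$ as
\[ (e_1,0),(0,e_1),\ldots,(e_m,0),(0,e_m),(e_m^*,0),(0,e_m^*),\ldots,(e_1^*,0),(0,e_1^*), \]
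and let $N\subset\Sp(V\oplus V)$ be the upper unitriangular subgroup. By the Bruhat decomposition, $\LG(\Q)$ is a finite union of cells $N_I(\Q)\Lambda_I$. Here $\Lambda_I$ is spanned by basis vectors, and $N_I\subset N$ is a product of root groups acting simply transitively on the cell. Let $h_I(a)=\Ht(a\Lambda_I)$, and let $j_I(a)$ be the determinant of $\operatorname{Ad}(a^{-1})$ on the Lie algebra of $N_I$.

Choose a relatively compact fundamental domain $\Omega$ for $N_I(\A)/N_I(\Q)$, of volume $1$. The sets $a\Omega a^{-1}$ are uniformly bounded for $a\in A^+$. So, for some constant $C$, the number of $\Lambda$ in the cell with $\Ht(a\Lambda)\le X$ is at most
\begin{multline*}
\operatorname{vol}\{u\in N_I(\A):\Ht(au\Lambda_I)\le CX\}\\
=j_I(a)\operatorname{vol}\{u\in N_I(\A):\Ht(u\Lambda_I)\le CX/h_I(a)\}.
\end{multline*}
The last volume is at most the number of $\Lambda\in\LG(\Q)$ with $\Ht(\Lambda)\le C^2X/h_I(a)$. By \eqref{eq:fmt} the cell contributes $O(j_I(a)h_I(a)^{-n-1}X^{n+1})$.

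It now suffices to show, for each cell containing a generic $\Lambda$, that the character $\delta j_Ih_I^{-n-1}$ decays along every edge of the cone $A^+$. On the $r$th edge we have $t_1=\ldots=t_r=t$ and $t_i=1$ for $i>r$. Let $W=\langle e_1,\ldots,e_r\rangle$. Since $N$ preserves $W\oplus W$, the dimension of $\Lambda\cap(W\oplus W)$ is constant on the cell. Call it $r-c$. Then $a$ acts on $\Lambda_I$ with weights $t^{-1},1,t$, of multiplicities $r-c$, $n-2r$, $r+c$. The Lie algebra of $N_I$ embeds in the tangent space $\operatorname{Sym}^2\Lambda_I^\vee$. It contains the weight spaces contracted by $a$, and none of those expanded by $a$. Therefore
\[ h_I=t^{2c},\qquad j_I=t^{(r+c)(r+c+1)+(r+c)(n-2r)},\qquad\delta=t^{-r(n-r-1)}, \]
and so
\[ \delta j_Ih_I^{-n-1}=t^{\,2r-c(n+1-c)}. \]
By Lemma~\ref{lem:iso} we have $1\le c\le r\le m$ and $(c,r)\ne(1,m)$. The exponent is therefore negative.
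\end{proof}

Let $\mathcal N(X)$ be the set of $G(\Z)$-orbits of generic $\Lambda$ such that $\Ht(\gamma\Lambda)\le X$ for some $\gamma\in G(\R)$.

\begin{proposition}\label{prop:count}
Let $\Psi\ge0$ be a $G(\Z/Q\Z)$-invariant function on $\LG(\Z/Q\Z)$, with mean $\overline\Psi$. Then
\[ \limsup_{X\to\infty}X^{-n-1}\sum_{\Lambda\in\mathcal N(X)}\Psi(\Lambda)\ll\overline\Psi, \]
where the implied constant depends only on $g$.
\end{proposition}

\begin{proof}
We use Bhargava's method of averaging over the group. Let $S(\gamma,X)$ be the sum of $\Psi(\Lambda)$ over generic $\Lambda$ with $\Ht(\gamma\Lambda)\le2X$. For $\Lambda\in\mathcal N(X)$ this inequality holds on a translate of a fixed neighbourhood of the identity in $G(\R)$, and the stabiliser of $\Lambda$ has order at most $2^{2g}$. So our sum is $O(\int_{G(\R)/G(\Z)}S(\gamma,X)\,d\gamma)$.

For each $\gamma$ we have $\limsup X^{-n-1}S(\gamma,X)\le2^{n+1}c_n\overline\Psi$. The quotient $G(\R)/G(\Z)$ is covered by a Siegel set. Each point of this set is a bounded left translate of $a$ or $\iota a\iota$ for some $a\in A^+$, and Haar measure has density $O(\delta(a))$ in these coordinates. Since $\iota$ preserves genericity, Lemma~\ref{lem:weights} bounds $X^{-n-1}S(\gamma,X)$ by an integrable function of $\gamma$. We conclude by Fatou's lemma.
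\end{proof}

We can now prove the first assertion of Theorem~\ref{thm:int}. By the Weil bounds there exists $p_0>n$ such that $C_f(\Q_p)\ne\emptyset$ whenever $p>p_0$ and $f$ mod $p$ is not a scalar multiple of a square. Let $\Sigma(f)$ consist of $\infty$, the primes $p\le p_0$, and the primes where $f$ mod $p$ is a scalar multiple (possibly zero) of a square. The average of $\#\Sigma(f)$ over $H(f)\le X$ is bounded. Indeed a prime $p\le X$ occurs with probability $O(p^{-2})$, and only $O(1)$ larger primes divide $\Delta$.

Let $S_0(f)\subset\Sel_2(J_f)$ be the subgroup of classes that are trivial at all places in $\Sigma(f)$. It has codimension $O(\#\Sigma(f))$. Write $f=cf^1$ with $f^1$ primitive, and let $\eps\in S_0(f)$. At $p\notin\Sigma(f)$ there is an integral model for $f^1$ of class $\eps$, by Theorem~\ref{thm:min}. At the other primes we use $\kappa(f^1)$, and at infinity we use $H\kappa(f^1/H)$ where $H=H(f^1)$. By Remark~\ref{rem:global}, if $\eps\ne0,w$ then we obtain an element of $\mathcal N(CH)$, for a constant $C$. This element determines $\pm f^1$ and $\eps$. Proposition~\ref{prop:count} now gives
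\[ \sum_{H(f)\le X}\#S_0(f)\ll\sum_{c\le X}(X/c)^{n+1}\ll X^{n+1}. \]
Hence $\dim\Sel_2(J_f)$ has bounded average.

\section{Twisting by one prime}\label{sec:twist}

From now on $f$ is an integral form with Galois group $S_n$. This excludes a set of density $0$. The $S_n$-module $M$ is faithful and irreducible, and $H^1(S_n,M)=\{0,w\}$ has order $2$; see \cite{Po}.

For $d_v\in\Q_v^\times$ let $L_v(d_v)\subset H^1(\Q_v,M)$ be the Kummer image of $J_{d_vf}(\Q_v)$. We need three local facts.
\begin{itemize}
\item[(L1)] The subgroup $L_v(d_v)$ is its own annihilator for the Tate pairing. It is killed by a quadratic form $q_v$ that refines this pairing and is independent of $d_v$. The sum of the $q_v$ vanishes on $H^1(\Q,M)$. See \cite[Section 4]{PR} and \cite{Mo}.
\item[(L2)] If $p$ is odd, $p^2\nmid\Delta$ and $d_p$ is a unit, then $L_p(d_p)=H^1_\ur(\Q_p,M)$. Indeed the equation defines a regular model with geometrically integral special fibre, so the component group is trivial.
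\item[(L3)] If $p\nmid2\Delta$ and $d_p$ has odd valuation, then $L_p(d_p)\cap H^1_\ur(\Q_p,M)=0$. Indeed inertia acts as $-1$ on the prime-to-$p$ torsion. So $L_p(d_p)$ is the image of the rational $2$-torsion, and no point of order $2$ can be halved over an unramified extension.
\end{itemize}
Let $\bd=(d_v)$, with $d_v$ a unit for almost all $v$. The conditions $L_v(d_v)$ define a Selmer group $\Sel(\bd)\subset H^1(\Q,M)$. We write $s(\bd)$ for the dimension of its image in $H^1(\Q,M)/\langle w\rangle$. For $d\in\Q^\times$ we have $\Sel(d)=\Sel_2(J_{df})$.

\begin{definition}
A prime $p\nmid2\Delta$ has {\em type $0$} if $\Frob_p$ has cycle type $(1,n-1)$, and {\em type $1$} if it has cycle type $(1,1,n-2)$. In either case we call $p$ {\em useful}.
\end{definition}

Let $h_p=\dim M(\Q_p)=\dim H^1_\ur(\Q_p,M)$. A prime of type $i$ has $h_p=i$. At a useful prime $f$ has a root, so $w$ is trivial and every twist of $C_f$ has a point. The two cycle types have densities $1/(n-1)$ and $1/(2n-4)$ in $S_n$, and the second accounts for a proportion $\tau=(n-1)/(3n-5)$ of their sum.

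For $p\nmid2\Delta$ and $\eps$ unramified at $p$, we put $\psi_p(\eps)=2^{h_p}-1$ if $\eps$ is trivial at $p$, and $\psi_p(\eps)=-1$ otherwise.

\begin{lemma}\label{lem:step}
Let $p\nmid2\Delta$. Suppose that $\bd$ and $\bd'$ differ only at $p$, that $d_p$ is a unit, and that $d'_p$ has odd valuation. Let $\rho_p$ be the mean of $\psi_p$ on $\Sel(\bd)$. Then $\rho_p$ is a non-negative integer, and $\Sel(\bd')\subset\Sel(\bd)$ if $\rho_p=0$. Moreover $s(\bd')=s(\bd)$ if $p$ has type $0$, and $s(\bd')=s(\bd)-1+2\rho_p$ if $p$ has type $1$.
\end{lemma}

\begin{proof}
The integer $\rho_p+1$ is the index of the image of $\Sel(\bd)$ in $H^1_\ur(\Q_p,M)$. Let $Z\subset H^1(\Q_p,M)$ be the image of the Selmer group with no condition at $p$. By Poitou--Tate duality and (L1), it is its own annihilator and is killed by $q_p$. If $\rho_p=0$ then $Z=H^1_\ur$, and by (L3) the group $\Sel(\bd')$ is the kernel of restriction to $p$ on $\Sel(\bd)$. If $p$ has type $1$ and $\rho_p=1$, then $Z\ne H^1_\ur$. The only other line in the plane $H^1(\Q_p,M)$ that is killed by $q_p$ is $L_p(d_p')$. So $Z=L_p(d'_p)$, and the dimension goes up by one. Finally, at a useful prime $w$ is trivial, and so belongs to both Selmer groups or to neither.
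\end{proof}

Let $\Pi$ be the Markov chain on $\Z_{\ge0}$ that sends $s$ to $s+1$, $s-1$, $s$ with probabilities $\tau2^{-s}$, $\tau(1-2^{-s})$, $1-\tau$. It is irreducible and aperiodic, and $(\alpha_r)$ satisfies the detailed balance equations. One step replaces $2^s$ by $(1-\tau/2)2^s+3\tau/2$ on average. It follows that
\begin{equation}\label{eq:mix}
\Pi^t(s,\cdot)\to\alpha\quad\text{as $t\to\infty$, uniformly for $s=o(t)$.}
\end{equation}

Now let $p$ be chosen uniformly from a finite set $P$ of useful primes at which $\bd$ is a unit, and let $\tau_P$ be the proportion of these that have type $1$. For $p$ of type $1$ the classes in $\Sel(\bd)\cap\{0,w\}$ contribute $2^{-s(\bd)}$ to $\rho_p$. So, by Lemma~\ref{lem:step}, the total variation distance between the law of $s(\bd')$ and $\Pi(s(\bd),\cdot)$ is
\begin{equation}\label{eq:disc}
\ll|\tau_P-\tau|+\frac1{\#\Sel(\bd)}\sum_{\substack{\eps\in\Sel(\bd)\\ \eps\ne0,w}}\Big|\frac1{\#P}\sum_{p\in P}\psi_p(\eps)\Big|.
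\end{equation}

\subsection*{Proof of Theorem~\ref{thm:int}}

Fix a small $\eta>0$, and enlarge $p_0$ so that $p_0>1/\eta$. Choose a congruence class of forms, modulo a power of $\prod_{p\le p_0}p$, on which $f$ has a root in $\Q_p$ and $\Delta$ has constant valuation, for each $p\le p_0$. Let $\mathcal K$ be a compact Jordan measurable set, of positive volume, of real forms with $\max|f_i|\le1$ and $\Delta\ne0$. We consider two cases. In the {\em definite case} all forms in $\mathcal K$ are negative definite. In the {\em soluble case} none is, and $\mathcal K$ fills all but a proportion $\eta$ of the available volume.

Let $\cF(X)$ be the set of $f$ in our congruence class with Galois group $S_n$, such that $f/X\in\mathcal K$ and $p^2\nmid\Delta$ for all $p>p_0$. By (A) the last condition removes a proportion $O(\eta)$, and $\#\cF(X)\asymp X^{n+1}$. For $d$ a product of distinct primes greater than $p_0$, let $\cF_d(X)$ be the subset on which these primes are useful. If $f\in\cF_d(X)$ then $C_{df}$ has points over every $\Q_p$.

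\begin{lemma}\label{lem:equi}
There is a constant $C$, depending on $d$ and the choices above, such that for every finite set $P$ of primes $p>p_0$ not dividing $d$,
\[ \limsup_{X\to\infty}X^{-n-1}\sum_{f\in\cF_d(X)}\ \sum_{\substack{\eps\in\Sel(d)\\ \eps\ne0,w}}\Big(\frac1{\#P}\sum_{p\in P\ \mathrm{useful}}\psi_p(\eps)\Big)^2\le\frac C{\#P}. \]
\end{lemma}

\begin{proof}
We first check that in the definite case each $\eps\in\Sel(d)$ is trivial at infinity. The group $L_\infty(d)$ has order $\#M(\R)/2^g$. This is $1$ if $g$ is even and $2$ if $g$ is odd. In the latter case $\Pic^1(\R)=\emptyset$ by \cite[Proposition 2.2]{GH}. So $w\notin L_\infty(d)$, and $w$ pairs non-trivially with the generator of $L_\infty(d)$. Since $w\in L_p(d)$ for all $p$, the claim follows by reciprocity.

In both cases, therefore, $\eps$ has a model everywhere locally, by Theorem~\ref{thm:min}. Lemma~\ref{lem:compact} gives a model for $f$ of norm $O(X)$ at infinity, and of norm $O(1)$ at $p\le p_0$ and at $p\mid d$. At all other primes there is an integral model. So Remark~\ref{rem:global} gives $\Lambda\in\mathcal N(C'X)$ whose model for $f$ is integral at each $p\in P$, with $C'$ independent of $P$. The content of $f$ is bounded, so each $\Lambda$ arises from $O(1)$ pairs $(f,\eps)$.

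Define $\Psi_p$ on $\LG(\F_p)$ to be $0$ unless the Lagrangian is regular and its form has factorisation type $(1,1,n-2)$. In that case let $\Psi_p=\pm1$ according as the class in $H^1(\F_p,M)\cong\Z/2\Z$ is trivial or not. Both classes occur, by Lang's theorem, and the two orbits have the same size. So $\Psi_p$ has mean $0$. If $p\nmid2\Delta$, the torsor defining the class of an integral model is finite \'etale over $\Z_p$. Hence $\Psi_p(\Lambda)=\psi_p(\eps)$ if $p$ is useful, and $\Psi_p(\Lambda)=0$ otherwise. We now apply Proposition~\ref{prop:count} to $\Psi=(\sum_{p\in P}\Psi_p/\#P)^2$, whose mean is at most $1/\#P$.
\end{proof}

We construct a random twist. Choose $f\in\cF(X)$ uniformly, and put $d_0=1$. Given $d_j$, choose $p$ uniformly from the useful primes in a finite set $P(d_j)$, and put $d_{j+1}=d_jp$. (If there are none we stop.) The set $P(d_j)$ is independent of $f$ and $X$. It consists of large primes that are squares in $\Q_v$ for all $v\le p_0$ and all $v\mid d_j$. By (L2), passing from $d_j$ to $d_{j+1}$ changes only the local condition at $p$.

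At each stage there are finitely many possible $d_j$. We may therefore take the sets $P(d_j)$ so large that, for all large $X$, both the probability of stopping and the expected value of \eqref{eq:disc} are at most $\eta2^{-j}$. For the numbers of primes of each type this follows from Chebyshev's inequality. For the second term in \eqref{eq:disc} it follows from Lemma~\ref{lem:equi} and the Cauchy--Schwarz inequality.

The mean of $s(d_0)$ is bounded independently of $X$, by Section~\ref{sec:count}. So by \eqref{eq:mix} there exists $k\ge2$ such that, for all large $X$, the law of $s(d_k)$ is within $O(\eta)$ of $\alpha$. As $d_k$ takes finitely many values, any property of $J=J_{d_kf}$ whose probability is bounded away from $0$ holds for a set of forms of positive lower density. Since we have twisted by at least two good primes, $J(\Q)$ has no odd torsion.

In the soluble case $\dim\Sel_2(J)=s(d_k)+1$. Taking $\eta$ small in terms of $r$ proves (i).

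In the definite case suppose that $s(d_k)=0$. If $g$ is odd then $w\notin\Sel_2(J)$, so $\Sel_2(J)=0$. If $g$ is even then $\Sel_2(J)=\{0,w\}$, and infinity is the only deficient place. By (C) the Cassels--Tate pairing on $\Sel_2(J)$ is non-degenerate. Whenever this pairing is non-degenerate we have $J(\Q)/2J(\Q)=0$ and $\Sha(J)[2^\infty]\cong\Sel_2(J)$. This proves (ii).

For (iii) we return to the soluble case. Here $\langle w,w\rangle=0$ by (C), noting that $c=0$ if $g$ is odd. The number of lifts of $w$ to $\Sel_4(J)$ is $\#\Sel_2(J)$ if $w$ is in the kernel of the pairing on $\Sel_2(J)$, and $0$ otherwise. The probability of choosing a given $d_k$ depends only on $f$ modulo a fixed integer. So (D), applied to each congruence class of the forms $d_kf$, shows that the expected number of lifts is at most $2+O(\eta)$. Let $\beta$ be the probability that $s(d_k)=1$ and $w$ is not in the kernel. Then
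\[ 2\alpha_0+4(\alpha_1-\beta)\le2+O(\eta). \]
Since $2\alpha_0+4\alpha_1=10\alpha_0>2.09$, we have $\beta>0.02$ for small $\eta$. On this event $\Sel_2(J)$ has dimension $2$ and the pairing is non-degenerate. This proves (iii).\qed

\section{The distribution of 2-Selmer ranks}\label{sec:two}

A form of Weil height at most $X$ may be written uniquely as $f/d$, where $f$ is integral, $H(f)\le X$, $1\le d\le X$, and $d$ is coprime to the content of $f$. Its Jacobian is $J_{df}$. We choose such a pair $(f,d)$ at random. The coprime pairs form a positive proportion of all pairs, so coprimality may be ignored when bounding error terms. Put
\[ \ell=\log\log X,\qquad B=\log\ell,\qquad Y=\exp(\ell^6). \]
With probability $1-o(1)$, the form $f$ has Galois group $S_n$, we have $p^2\nmid\Delta$ for all $p>B$, there are at most $\ell^2$ primes dividing $\Delta$, and $\dim\Sel_2(J_f)\le B$. The second statement is (A), and the last follows from Theorem~\ref{thm:int}. We assume all of these.

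Divide $(Y,X^{1/4}]$ into intervals $(Z,(1+\vartheta)Z]$ with $\vartheta\asymp1/\log X$. Write $d=d_1p_1\cdots p_k$, where the $p_j$ are the prime factors of $d$ in this range. The usual estimates for the number of prime factors show that, with probability $1-o(1)$, the $p_j$ lie in distinct intervals, $k\sim\ell$, the integer $d_1$ has at most $\ell^{1/2}$ prime factors, and $d\le(1+\vartheta)^{-k}X$. We condition on $f$, on $d_1$ and on the intervals containing the $p_j$. Outside an event of probability $o(1)$, the $p_j$ are then independent and uniformly distributed among the primes in their intervals. Coprimality is no constraint on them, because the content of $f$ has no prime factor greater than $B$.

By a {\em block} we mean the set of primes in one of our intervals $I$ that lie outside a finite set of primes $\Sigma$, and have prescribed classes in $\Q_v^\times/(\Q_v^\times)^2$ for all $v\in\Sigma$. We write $\pi(I)$ for the number of primes in $I$.

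\begin{lemma}\label{lem:cheb}
Fix $A\ge1$. The following holds for all but $o(X^{n+1})$ forms $f$. Let $F/\Q$ be a multiquadratic extension of degree at most $A$, unramified at the primes dividing $\Delta$. Let $\eps\in H^1(F,M)$ with $\eps\ne0,w$. Let $P\subset I$ be a block whose primes split completely in $F$. Suppose that the primes in $\Sigma$, and those at which $F$ or $\eps$ ramifies, have product at most $X^A$. Then for each cycle type $\sigma$,
\[ \Big|\sum_{p\in P,\ \Frob_p\in\sigma}\ \sum_{\mathfrak p\mid p}\psi_{\mathfrak p}(\eps)\Big|\le\exp(-2\ell^2)\,\pi(I), \]
where primes that divide $\Delta$, or at which $\eps$ ramifies, are omitted.
\end{lemma}

\begin{proof}
The indicator function of $P$ in $I$ is an average of functions $\pm\chi_e$, where $\chi_e$ is the character of $\Q(\sqrt e)$ and $e$ is supported on $\Sigma$. Fix $e$, and let $F_1=F(M,\sqrt e)$. The group $\Gal(F_1/F)$ is $S_n$ or $S_n\times\Z/2\Z$, so its $H^1$ with coefficients in $M$ is $\{0,w\}$. Each conjugate of $\eps$ under $\Gal(F/\Q)$ therefore restricts over $F_1$ to a non-zero homomorphism to $M$. This is surjective, since $M$ is irreducible. Together these homomorphisms cut out a Galois extension $E/\Q$, and $N=\Gal(E/F_1)$ is a $\Gal(F_1/F)$-submodule of a power of $M$.

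Apart from $O(\log X)$ primes, the summand (extended by zero) is the value at $\Frob_p$ of a bounded class function on $\Gal(E/\Q)$. By surjectivity this function has mean $0$ on every coset of $N$. So its product with $\chi_e$ is a bounded linear combination of irreducible characters $\chi$ that are non-trivial on $N$.

We claim that the field $E_\chi$ cut out by such a character contains $\Q(M)$. The kernel of $\chi$ acts trivially on $N/(N\cap\ker\chi)\ne0$, and hence on a simple quotient $N'$ of this module. The normal $2$-subgroup $\Gal(E/\Q(M))$ also acts trivially on $N'$. So $N'\cong M$, and the claim follows.

The fields $E_\chi$ have bounded degree and discriminant at most $X^{O(1)}$. Taking $\eta$ small in (B), we find that at most $X^{1/5}$ fields of this size are exceptional. Each has $O(1)$ quadratic subfields. The number of $f$ for which $\Q(\sqrt\Delta)$ is a given one of these subfields is $O(X^{n+1/2}\log X)$ by the large sieve, since about half of the classes are excluded modulo each unramified prime. So for all but $o(X^{n+1})$ forms no $E_\chi$ is exceptional. As $\log Y=\ell^6$, our sum is then $O(\exp(-c\ell^3)\vartheta^{-1}\pi(I))$, which is small enough.
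\end{proof}

The {\em block of $p_j$} is the block containing $p_j$ for which $\Sigma$ consists of the primes up to $B$ and the primes dividing $d/p_j$. There are at most $2^{2\ell}$ blocks for this $\Sigma$. So with probability $1-o(1)$ the block of every $p_j$ has at least $\exp(-\ell^2)\pi(I)$ elements.

These blocks do not depend on $f$, and $f$ is equidistributed modulo the product of any two primes up to $X^{1/4}$. By a second moment calculation, the proportion of primes of a given cycle type in a block of this size differs from the density of that type in $S_n$ by $O(Y^{-1/3})$, on average over $f$. In the same way, with probability $1-o(1)$ each cycle type occurs for $\gg\ell$ of the $p_j$.

We now also condition on which of the $p_j$ are useful, and number them so that the useful ones come last. They remain independent. Let $\bd_j$ be equal to $1$ at $p_{j+1},\ldots,p_k$ and to $d$ at all other places, and put $s_j=s(\bd_j)$. By (L2), the conditions defining $\Sel(\bd_0)$ and $\Sel_2(J_f)$ differ at $O(\ell^{1/2})$ places. So $s_0\ll\ell^{1/2}$. Again by (L2), the group $\Sel(\bd_{j-1})$ depends on $p_j$ only through its block. We may therefore condition on that block and on the other primes, and apply Lemma~\ref{lem:step}, together with Lemma~\ref{lem:cheb} for $F=\Q$. Each error term below, summed over $j$, has expected value $o(1)$.

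Suppose that $p_j$ is not useful. The conditional probability that $s_j>s_{j-1}$ is, up to an error term, at most the mean of $\rho_p$. This is $O(2^{-s_{j-1}})$ plus an error term. So with probability $1-o(1)$ there is no increase at any such step with $s_{j-1}\ge\ell^{1/2}$. Since $s_j-s_{j-1}=O(1)$, we still have $s_j\ll\ell^{1/2}$ at the end of these steps.

Suppose that $p_j$ is useful. By \eqref{eq:disc}, the conditional law of $s_j$ is $\Pi(s_{j-1},\cdot)$, up to an error term. Moreover the parity $\nu$ of the number of deficient places of $C_{df}$ depends on $p_j$ only through its block. Indeed $C_{df}$ has points at $p_j$, and at every prime $p>B$ not dividing $d$. There are $\gg\ell$ such steps. So by \eqref{eq:mix}, for each fixed $b\ge0$,
\begin{equation}\label{eq:law}
\text{$s_{k-b}$ has limiting law $\alpha$, and is asymptotically independent of $\nu$.}
\end{equation}

If $g$ is even then $\Pic^1\cong\Pic^{g-1}$, so $w\in\Sel_2(J_{df})$ by (C). If $g$ is odd then an $n$-cycle fixes no odd subset modulo complements. So $w$ is non-zero and unramified at a prime $p_j$ of this cycle type, and $w\notin\Sel_2(J_{df})$ by (L3). Together with \eqref{eq:law} this proves Theorem~\ref{thm:weil}(ii).

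The chain $\Pi$ changes parity with constant probability, so $\alpha$ gives mass $1/2$ to the even integers. By (C) and \eqref{eq:law}, it follows that $r_\infty(J_{df})$ is even with probability $1/2+o(1)$. To finish we must show that $r_\infty(J_{df})\ge2$ has probability $o(1)$. For this we need one more fact about $2$-Selmer groups.

\begin{lemma}\label{lem:ram}
For each $\eta>0$ there exists $b$ such that, with probability at least $1-\eta-o(1)$, every $\eps\in\Sel_2(J_{df})$ other than $0$ and $w$ is ramified at one of $p_{k-b+1},\ldots,p_k$.
\end{lemma}

\begin{proof}
For $k-b\le j\le k$, let $T_j$ be the image modulo $w$ of the group of classes in $\Sel(\bd_{k-b})$ that are trivial at $p_{k-b+1},\ldots,p_j$. If the conclusion fails then $T_k\ne0$, by (L3). The group $T_{j-1}$ depends on $p_j$ only through its block. If it is non-zero then Lemma~\ref{lem:cheb} shows that $T_j\ne T_{j-1}$ with conditional probability at least $\tau/2$, up to an error term. This can happen for at most $s_{k-b}$ values of $j$. So for every $r$,
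\[ \Prob(T_k\ne0)\le\Prob(s_{k-b}>r)+\frac{2r}{\tau b}+o(1). \]
By \eqref{eq:law} it suffices to choose $r$ large, and then $b$ large.
\end{proof}

\section{Completion of the proof}\label{sec:proof}

Let $S^{(j)}$ be the image of $\Sel_{2^j}(J_{df})$ in $\Sel_2(J_{df})$. These spaces decrease with $j$, and their intersection has dimension $r_\infty(J_{df})$.

\begin{proposition}\label{prop:drop}
Fix $j\ge1$ and $i\ge0$, and put $q=p_{k-i}$. Let $\cE$ be the event that $\dim S^{(j)}\ge2$ and some element of $S^{(j)}$ is ramified at $q$. Then
\[ \Prob(\cE)\le2\Prob(S^{(j+1)}\ne S^{(j)})+o(1). \]
\end{proposition}

This implies Theorem~\ref{thm:weil}(i). Indeed, let $\eta$ and $b$ be as in Lemma~\ref{lem:ram}. If $r_\infty\ge2$ then each $S^{(j)}$ contains a class other than $0$ and $w$. Summing the proposition over $i<b$, and averaging over $j\le t$, we obtain for every $r$
\[ \Prob(r_\infty\ge2)\le\eta+2b\Big(\frac rt+\Prob(\dim\Sel_2(J_{df})>r)\Big)+o(1). \]
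By part (ii), the middle term is less than $\eta$ for suitable $r$ and $t$.

We prove the proposition in four steps. We fix a large integer $N$, and let $X\to\infty$ before letting $N\to\infty$.

\subsection*{Step 1: Reduction to a grid}

No class is ramified at a prime of type $0$, so we may suppose that $q$ has type $1$. We condition on the types of the useful primes. With probability $1-o(1)$ at least $j$ have type $0$. Choose $j$ of these, and condition on all the primes other than these and $q$. Let $d^\flat$ be the part of $d$ that is now fixed.

For each of the $j$ chosen primes, sort its possible values by their classes modulo squares at the primes up to $B$ and the primes dividing $\Delta d^\flat$. There are $\exp(O(\ell^2))$ classes, and with probability $1-o(1)$ at least $Y^{1/2}$ values. So we may cut the classes into cells of $N^2$ primes, with a negligible number left over. We condition on the $j$ cells that occur.

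Next condition on the block of $q$ for the set $\Sigma$ consisting of the primes up to $B$, those dividing $d^\flat$, and those in the cells. Let $P$ be the set of primes of type $1$ in this block. With probability $1-o(1)$ we have $\#P\ge\exp(-\ell^2)\pi(I)$, where $I$ is the interval containing $q$. By quadratic reciprocity, for $p$ in a cell the Legendre symbol $(p/q)$ is constant on the block. We split each cell according to this symbol, and cut the parts into sets of $N+1$ primes. This loses a proportion $O(1/N)$.

After a last conditioning, our $j+1$ primes are uniformly distributed on a product $Z_1\times\ldots\times Z_j\times P$ with $\#Z_a=N+1$. Fix a base prime $z_a\in Z_a$ for each $a$, and put $d_0=d^\flat z_1\cdots z_j$. Let $F$ be the field generated by the $\sqrt{pz_a}$, for $p\in Z_a\setminus\{z_a\}$ and $1\le a\le j$. The real place, the primes dividing $2\Delta d^\flat$ and the primes in the block all split completely in $F$.

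Let $\Gamma=\Gal(F/\Q)$. It has a basis $(\sigma_p)$ dual to these $jN$ square roots. Put $R=\Z_2[\Gamma]$ and $\Rbar=R/2R$, and let $\fm$ be the maximal ideal of $R$. The products $t_I=\prod_{p\in I}(\sigma_p-1)$ form a basis of $R$, where from now on $I$ denotes a set of non-base primes. For a vector or matrix $A$ over $R$ or $\Rbar$ we write $A=\sum A_It_I$.

Let $\mathcal G$ be the collection of the $N^j$ sets $I$ that contain exactly one prime from each $Z_a$. For $I\in\mathcal G$ let $\chi_I$ be the character of $\Gamma$ that is $-1$ on $\sigma_p$ precisely for $p\in I$. The twists of $J_{d_0qf}$ by the $\chi_I$ account for all but a proportion $O(j/N)$ of our product, and
\begin{equation}\label{eq:spec}
\chi_I(A)=\sum_{I'\subset I}(-2)^{\#I'}A_{I'}.
\end{equation}

Consider the local conditions $L_v(d_0q)$ for $v\ne q$, with the unramified condition at $q$. By (L2) they are independent of $q\in P$. Let $r$ be the dimension of the Selmer group they define. Twisting by $\chi_I$ changes no local condition on $M$, so $r\le\dim\Sel_2(J_{df})+1$. By Theorem~\ref{thm:weil}(ii) we may assume that $r$ is bounded independently of $N$ and $X$, at the cost of an event of arbitrarily small probability.

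\subsection*{Step 2: A matrix for the Selmer groups}

Fix $q\in P$, and put $J=J_{d_0qf}$ and $W=J[2^\infty]\otimes R$, where the Galois group acts on $R$ through $\Gamma$. Let $\Sigma'$ consist of $\infty$, the primes dividing $2\Delta d^\flat$, and the primes in $P$. Let $\mathfrak G$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma'$ and the sets $Z_a$. For $v\in\Sigma'$ let $U_v$ be the subcomplex of the cochain complex $C^\bullet(\Q_v,W)$ consisting of $C^0$ and the Kummer cocycles in $C^1$. Thus
\[ U_v=\big[J[2^\infty]\to(J(\overline\Q_v)/J(\Q_v))[2^\infty]\big]\otimes R. \]
We form the Selmer complex
\[ \cC_q=\operatorname{Cone}\Big(C^\bullet(\mathfrak G,W)\oplus\bigoplus_{v\in\Sigma'}U_v\to\bigoplus_{v\in\Sigma'}C^\bullet(\Q_v,W)\Big)[-1]. \]
No terms are needed for the primes in $Z_a$. They have type $0$, so all local cohomology vanishes there for modules whose composition factors are $M$.

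The subcomplexes killed by the ideals $\fm$, $(2)$ and $(2^e,\ker\chi_I)$ are the Selmer complexes of $M$, of $M\otimes\Rbar$, and of the $2^e$-torsion of the twist of $J$ by $\chi_I$. These modules and their local conditions are self-dual, and they have no invariants over $\Q$. So, by Poitou--Tate duality, each complex has cohomology only in degrees $1$ and $2$, its $H^1$ is the Selmer group, and its $H^2$ has the same order.

Both terms of $U_v$ are divisible. Hence every term of $\cC_q$ is a direct sum of copies of $E=R\otimes\Q_2/\Z_2$, which is the injective hull of $R/\fm$ and has endomorphism ring $R$. Such a complex is the direct sum of a contractible complex and a minimal one, that is, one whose differential vanishes on the $\fm$-torsion. The multiplicities of $E$ in the minimal complex are the dimensions of the cohomology groups of $\cC_q[\fm]$. So $\cC_q$ is homotopy equivalent to a complex in degrees $1$ and $2$, given by a square matrix over $R$.

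Let $\cC'$ be obtained from $\cC_q[2]$ by imposing the unramified condition at $q$. It is independent of $q$. By the same argument over the self-injective ring $\Rbar$, it is homotopy equivalent to a complex $A':\Rbar^r\to\Rbar^r$. We fix such an equivalence.

Let $\cC''$ be obtained from $\cC_q[2]$ by allowing all $1$-cocycles at $q$. It contains both $\cC'$ and $\cC_q[2]$. Since $q$ has type $1$ and splits in $F$, each quotient is a free $\Rbar$-module of rank $1$, placed in degree $1$. A prime $\mathfrak q$ of $F$ above $q$ determines a generator of $\cC''/\cC'$. Let $v_{\mathfrak q}\in H^2(\cC')=\operatorname{coker}A'$ be its image under the connecting map, and let $v\in\Rbar^r$ be any lift of $v_{\mathfrak q}$. Then $\cC''$ is homotopy equivalent to $(A'\ v):\Rbar^{r+1}\to\Rbar^r$, with the map to $\cC''/\cC'$ given by the last coordinate. Passing to the subcomplex $\cC_q[2]$ adds one row to this matrix.

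The resulting complex $\Rbar^{r+1}\to\Rbar^{r+1}$ is the direct sum of a contractible complex and the $2$-torsion in the minimal complex for $\cC_q$. We lift the changes of basis involved to $\GL_{r+1}(R)$. This shows that $\cC_q$ is homotopy equivalent to $A:E^{r+1}\to E^{r+1}$, where
\begin{equation}\label{eq:border}
A\equiv\begin{pmatrix}A'&v\\ *&*\end{pmatrix}\pmod2.
\end{equation}
Consequently, for the twist by $\chi_I$, the space $S^{(e)}$ consists of the reductions mod $2$ of the solutions of $\chi_I(A)a\equiv0\pmod{2^e}$. A class is ramified at $q$ if and only if its last coordinate is non-zero.

\subsection*{Step 3: The last column is random}

By Shapiro's lemma, $S'=H^1(\cC')$ is a subgroup of $H^1(F,M)$. Its order is bounded independently of $X$. The group $H^2(\cC')$ contains the cokernel of the map from $H^1(\mathfrak G,M\otimes\Rbar)$ to the sum of the local $H^1$ modulo the local conditions. By Poitou--Tate duality this cokernel embeds in the dual of $S'$. It contains $v_{\mathfrak q}$, and the corresponding functional is the restriction map $S'\to H^1_\ur(F_{\mathfrak q},M)\cong\F_2$.

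Now choose $q\in P$ and $\mathfrak q\mid q$ uniformly at random. By Lemma~\ref{lem:cheb} and Fourier inversion, this functional is asymptotically equidistributed among those that kill $S'\cap\{0,w\}$. Since $\#H^2(\cC')=\#S'$, this means that $v_{\mathfrak q}$ is asymptotically equidistributed in a submodule of $H^2(\cC')$ of index at most $2$. We choose the lift $v$ uniformly at random. It is then asymptotically equidistributed in a submodule of $\Rbar^r$ of index at most $2$. Such a submodule contains $\fm\Rbar^r$. So, up to $o(1)$ in total variation, the vectors $v_I\in\F_2^r$ for $I\in\mathcal G$ are independent and uniformly distributed.

\subsection*{Step 4: A union bound}

We know nothing about the dependence of $A$ on $q$ beyond \eqref{eq:border}, and so we allow for every possibility. Consider the data
\[ \mathbf a=(A_{I'}\bmod2^{j+1})_{\#I'<j}. \]
It takes at most $\exp(O(N^{j-1}))$ values, where the implied constant depends on $j$ and $r$. By \eqref{eq:spec}, for $I\in\mathcal G$ we have
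\[ \chi_I(A)\equiv B_I+2^jA_I\pmod{2^{j+1}}, \]
where $B_I$ depends only on $\mathbf a$. In particular $\mathbf a$ determines the set $\mathcal G(\mathbf a)$ of those $I$ for which $\cE$ holds.

For each $\mathbf a$ and each $I\in\mathcal G(\mathbf a)$, choose a vector $a$ with odd last coordinate such that $B_Ia\equiv0\pmod{2^j}$. By the Smith normal form, the solutions of $u^TB_I\equiv0\pmod{2^j}$ also reduce mod $2$ to a space of dimension at least $2$. So we may choose a solution $u$ that is non-zero mod $2$ and has even last coordinate.

Suppose that $S^{(j+1)}=S^{(j)}$ for the twist by $\chi_I$. Then $\chi_I(A)a'\equiv0\pmod{2^{j+1}}$ for some $a'\equiv a\pmod2$. Therefore
\[ u^TB_Ia+2^ju^TA_Ia\equiv u^T\chi_I(A)(a-a')\equiv0\pmod{2^{j+1}}. \]
Let $\overline u,\overline a\in\F_2^r$ be given by the first $r$ coordinates of $u$ and $a$. By \eqref{eq:border},
\[ u^TA_Ia\equiv\overline u^{\,T}A'_I\overline a+\overline u^{\,T}v_I\pmod2. \]
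Thus $\overline u^{\,T}v_I$ takes a value prescribed by $\mathbf a$ and $I$. Since $\overline u\ne0$, for uniformly distributed $v_I$ this has probability $1/2$.

Fix $\eta>0$. For each $\mathbf a$, Hoeffding's inequality shows that the probability that more than $\frac12\#\mathcal G(\mathbf a)+\eta N^j$ of these equations hold is at most $\exp(-2\eta^2N^j)+o(1)$. If $N$ is large, the sum of these probabilities over all $\mathbf a$ is less than $\eta+o(1)$. So, except with this probability, at most $\frac12\#\mathcal G(\mathbf a)+\eta N^j$ of the twists satisfy both $\cE$ and $S^{(j+1)}=S^{(j)}$, whichever value of $\mathbf a$ occurs.

Undoing the conditioning, and letting $\eta$ and the losses in Step~1 tend to $0$, we obtain
\[ \Prob(\cE\text{ and }S^{(j+1)}=S^{(j)})\le\tfrac12\Prob(\cE)+o(1). \]
This proves Proposition~\ref{prop:drop}, and completes the proof of Theorem~\ref{thm:weil}.\qed

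\begin{thebibliography}{BSW2}

\bibitem[BG]{BG} M.~Bhargava and B.H.~Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, in {\em Automorphic representations and $L$-functions}, Tata Inst. Fundam. Res., Mumbai, 2013, 23--91.

\bibitem[BGW]{BGW} M.~Bhargava, B.H.~Gross and X.~Wang, A positive proportion of locally soluble hyperelliptic curves over $\Q$ have no point over any odd degree extension, with an appendix by T.~and V.~Dokchitser, {\em J. Amer. Math. Soc.} {\bf 30} (2017), 451--493.

\bibitem[BSS]{BSS} M.~Bhargava, A.~Shankar and A.~Swaminathan, {\em The second moment of the size of the 2-Selmer group of elliptic curves}, \url{https://arxiv.org/abs/2110.09063}

\bibitem[BSW1]{BSW1} M.~Bhargava, A.~Shankar and X.~Wang, {\em Squarefree values of polynomial discriminants II}, \url{https://arxiv.org/abs/2207.05592}

\bibitem[BSW2]{BSW2} M.~Bhargava, A.~Shankar and X.~Wang, {\em Geometry-of-numbers methods over global fields II: Coregular representations}, \url{https://arxiv.org/abs/2604.16978}

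\bibitem[FL]{FL} T.A.~Fisher and M.~Liu, {\em Minimisation of 2-coverings of genus 2 Jacobians}, arXiv preprint, September 2023.

\bibitem[FY]{FY} T.A.~Fisher and J.~Yan, {\em Computing the Cassels--Tate pairing on the 2-Selmer group of a genus 2 Jacobian}, \url{https://arxiv.org/abs/2306.06011}

\bibitem[FMT]{FMT} J.~Franke, Yu.I.~Manin and Yu.~Tschinkel, Rational points of bounded height on Fano varieties, {\em Invent. Math.} {\bf 95} (1989), 421--435.

\bibitem[GH]{GH} B.H.~Gross and J.~Harris, Real algebraic curves, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 14} (1981), 157--182.

\bibitem[KP]{KP} D.~Keliher and S.W.~Park, {\em Distribution of Selmer ranks in prime cyclic extensions}, \url{https://arxiv.org/abs/2607.01126}

\bibitem[KMR]{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, A Markov model for Selmer ranks in families of twists, {\em Compos. Math.} {\bf 150} (2014), 1077--1106.

\bibitem[LS]{LS} R.J.~Lemke Oliver and A.~Smith, {\em Faithful Artin induction and the Chebotarev density theorem}, \url{https://arxiv.org/abs/2405.08383}

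\bibitem[MR]{MR} B.~Mazur and K.~Rubin, Organizing the arithmetic of elliptic curves, {\em Adv. Math.} {\bf 198} (2005), 504--546.

\bibitem[Mo]{Mo} A.~Morgan, Quadratic twists of abelian varieties and disparity in Selmer ranks, {\em Algebra \& Number Theory} {\bf 13} (2019), 839--899.

\bibitem[N]{N} J.~Nekov\'a\v{r}, {\em Selmer complexes}, Ast\'erisque {\bf 310}, 2006.

\bibitem[Pe]{Pe} E.~Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, {\em Duke Math. J.} {\bf 79} (1995), 101--218.

\bibitem[PlR]{PlR} V.~Platonov and A.~Rapinchuk, {\em Algebraic groups and number theory}, Academic Press, Boston, 1994.

\bibitem[Po]{Po} H.~Pollatsek, First cohomology groups of some linear groups over fields of characteristic two, {\em Illinois J. Math.} {\bf 15} (1971), 393--417.

\bibitem[PR]{PR} B.~Poonen and E.~Rains, Random maximal isotropic subspaces and Selmer groups, {\em J. Amer. Math. Soc.} {\bf 25} (2012), 245--269.

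\bibitem[PSc]{PSc} B.~Poonen and E.F.~Schaefer, Explicit descent for Jacobians of cyclic covers of the projective line, {\em J. reine angew. Math.} {\bf 488} (1997), 141--188.

\bibitem[PSt]{PSt} B.~Poonen and M.~Stoll, The Cassels--Tate pairing on polarized abelian varieties, {\em Ann. of Math.} {\bf 150} (1999), 1109--1149.

\bibitem[SW]{SW} A.~Shankar and X.~Wang, Rational points on hyperelliptic curves having a marked non-Weierstrass point, {\em Compos. Math.} {\bf 154} (2018), 188--222.

\bibitem[Sm]{Sm} A.~Smith, {\em The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, \url{https://arxiv.org/abs/2207.05674} and \url{https://arxiv.org/abs/2207.05143}

\bibitem[Sw]{Sw} A.~Swaminathan, {\em A new parametrization for ideal classes in rings defined by binary forms, and applications}, \url{https://arxiv.org/abs/2011.13578}

\bibitem[SD]{SD} H.P.F.~Swinnerton-Dyer, The effect of twisting on the 2-Selmer group, {\em Math. Proc. Cambridge Philos. Soc.} {\bf 145} (2008), 513--526.

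\end{thebibliography}

\end{document}
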